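\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\calclayout

\newcommand{\kk}{\mathbb{K}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Flt}{Flt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{assumption}[theorem]{Assumption}
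\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[An effective characterization of diagonal actions]{An effective characterization of diagonal actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a rationally connected variety of dimension $n$ and let $G$ be a finite abelian group of birational self-maps of $X$ containing $(\zz/p)^n$, where $p$ is a prime.
We prove that if $p\geq 100n$, then $X$ is rational and $G$ is conjugate to a subgroup of the diagonal torus of $\pp^n$.
This fails for every odd prime $p\leq 2n$, so the optimal threshold grows linearly with the dimension.
The known results in arbitrary dimension, due to Xu and Moraga, rely on the boundedness of Fano varieties and give no explicit threshold.
Our proof uses Newton--Okounkov bodies and the flatness theorem, and it applies more generally to uniruled varieties on which the group has a fixed point.
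\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties are defined over an algebraically closed field $\kk$ of characteristic zero.

A finite group $G\subset\Bir(X)$ of birational self-maps of an $n$-dimensional variety $X$ is {\em birationally diagonal} if some birational map $X\dashrightarrow\pp^n$ conjugates $G$ into the diagonal torus $\gm^n\subset\Aut(\pp^n)$.
The basic example is the $p$-torsion subgroup $(\zz/p)^n$ of the torus itself.

When $X$ is rationally connected and $p>n+1$ is a prime, $n$ is the largest possible rank of a finite $p$-subgroup of $\Bir(X)$, see~\cite{Xu20}.
One may then ask whether the basic example is the only one of this rank.
This asks for much more than a bound on the rank: starting from a finite group, one has to prove that $X$ is rational and to produce a torus acting on it.
For each $n$, results of this kind are known for all sufficiently large primes.
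Their proofs go through Birkar's boundedness of Fano varieties~\cite{Bir21}, and they leave open how large the prime has to be.
To our knowledge, no explicit bound was available in any dimension $n\geq 4$.

In this article we solve this problem up to a constant factor.

\begin{introthm}
\label{thm:main}
Let $X$ be a rationally connected variety of dimension $n\geq 1$ and let $G\subset\Bir(X)$ be a finite abelian group.
Assume that $G$ contains $(\zz/p)^n$ for a prime
\[
p\geq 100n.
\]
Then $X$ is rational and $G$ is birationally diagonal.
In particular, for such $p$, all subgroups of the Cremona group $\Bir(\pp^n)$ isomorphic to $(\zz/p)^n$ are conjugate.
\end{introthm}

The next statement shows that a linear bound is the best one can have for rationally connected varieties.

\begin{introthm}
\label{thm:lower}
Let $n$ and $N$ be integers with $3\leq N\leq 2n$.
There is a smooth projective rationally connected variety of dimension $n$ with a faithful action of $(\zz/N)^n$ which has a fixed point and is not birationally diagonal.
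\end{introthm}

The closest earlier results are the following:
\begin{enumerate}
\item
in dimension two, Beauville~\cite{Bea07} proved that every subgroup $(\zz/p)^2\subset\Bir(\pp^2)$ with $p\geq 5$ is birationally diagonal;

\item
in dimension three, Prokhorov~\cite{Pro11} bounded the rank of elementary abelian $p$-groups acting on rationally connected varieties, and Prokhorov and Shramov~\cite{PS18} proved that for $p\geq 17$ all $p$-groups acting faithfully on such varieties are abelian of rank at most three;

\item
in arbitrary dimension, Xu~\cite{Xu18} used the boundedness of Fano varieties to find a constant $R(n)$ such that a rationally connected $n$-fold with $(\zz/p)^n\subset\Bir(X)$ and $p>R(n)$ is rational;

\item
Moraga~\cite[Theorem 2]{Mor20} proved that $(\zz/N)^n\subset \Aut(X)$ is birationally diagonal if $X$ is of Fano type and $N$ is large in terms of $n$.
His proof uses the boundedness of complements and of Fano varieties, together with the characterization of toric varieties in~\cite{BMSZ18}.
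It also yields a compatible log Calabi--Yau structure on $X$, which we do not consider here;

\item
explicit bounds are known for the group alone.
Building on Haution's fixed point theorems~\cite{Hau19}, Xu~\cite{Xu20} obtained the rank bound quoted above, and Koll\'ar and Zhuang~\cite{KZ24} bounded the rank of abelian $p$-groups for all $p$.
Loginov~\cite{Log26} has completed the list of finite abelian groups acting on rationally connected threefolds.
\end{enumerate}

We deduce Theorem~\ref{thm:main} from a statement about arbitrary varieties, in which the exponent of the group need not be prime.
The bound is expressed through the {\em flatness constant} $\Flt(n)$ of the geometry of numbers, see \S\ref{subsec:convex}.

\begin{introthm}
\label{thm:general}
Let $X$ be a smooth projective variety of dimension $n\geq 1$ and let $G\subset\Aut(X)$ be a finite abelian group.
Assume that a subgroup $G_0\simeq(\zz/N)^n$ of $G$ fixes a point of $X$, and that
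\[
N\geq 50\Flt(n).
\]
Then $X$ is $G$-equivariantly birational to a product $\pp^r\times Z$, where
\begin{enumerate}
\item $G$ acts on $\pp^r$ through the diagonal torus; and,
\item $Z$ is a smooth projective $G$-variety, possibly a point, which is not uniruled.
\end{enumerate}
\end{introthm}

Wang and Xue~\cite{WX26} have recently proved that $\Flt(n)<2n$, and this gives the number $100n$.
Theorem~\ref{thm:general} does not depend on their preprint.
With the earlier estimate of Reis and Rothvoss~\cite{RR23} in its place, Theorem~\ref{thm:main} holds with a bound of order $n\log^3(2n)$.

We do not determine the exact threshold.
Beauville's theorem shows that Theorem~\ref{thm:lower} accounts for all the exceptional odd primes when $n=2$, and it would be interesting to know whether $p>2n$ suffices in every dimension.
We also do not claim that the varieties of Theorem~\ref{thm:lower} are rational, so the threshold for the Cremona group alone could be smaller.

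\section{Strategy of proof}

Theorem~\ref{thm:general} follows by induction once we construct, on a uniruled $X$, a birational $\gm$-action commuting with $G$.
We do this in four stages.
Neither the minimal model program nor any boundedness theorem is used.

A fixed point of $G_0$ gives a valuation $\nu$ with values in a lattice $M$ of rank $n$.
The character of an eigenfunction $f$ is the class of $\nu(f)$ in $M/NM$.
In Section~\ref{sec:adjoint}, we show that every interior lattice point of the Newton--Okounkov body of a big divisor $L$ is the value of a section of $K_X+L$.

In Section~\ref{sec:thin}, we use uniruledness to choose $L$ so that its body is just large enough to cover $M_\rr$ by lattice translates, with a fixed margin.
The system $|K_X+L|$ is then birational.
On the other hand, by the flatness theorem, its set of values $A$ has width less than $N$ with respect to some integral linear form $\ell$.
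Hence the $\zz/N$-grading of $H^0(X,K_X+L)$ defined by $\ell$ lifts to a $\zz$-grading.
This gives a $\gm$-action on the ambient projective space, and we must prove that it preserves the image of $X$.
We have no control on the degrees of the equations of this image, so a further argument is needed.

In Section~\ref{sec:walls}, we show that $\ell$ is induced by a divisorial valuation.
For this, we move from one fixed point to the next along invariant curves, and prove that the set $A$ does not change along the way.

In Section~\ref{sec:proofs}, we suppose that the $\gm$-translates of the image of $X$ sweep out a variety of dimension $n+1$.
This variety carries an adjoint form of degree three.
From it, we obtain two sections of $K_X+3(K_X+L)$ whose orders along the divisorial valuation differ by almost $N$.
This contradicts the bound on the width.
Only widths of multiples of $L$ bounded independently of $n$ are ever compared with $N$, which is why the final bound is a constant multiple of $\Flt(n)$.

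\section{Preliminaries}

\subsection{Convex bodies and lattices}
\label{subsec:convex}
Let $M$ be a lattice of rank $n$, with dual $M^\vee$.
A {\em convex body} is a compact convex subset of $M_\rr$ with non-empty interior.
We write $S\preceq S'$ if $S$ is contained in a translate of $S'$.

The {\em width} of a convex body $\Gamma$ with respect to $\ell\in M^\vee$ is $w_\ell(\Gamma):=\max_\Gamma\ell-\min_\Gamma\ell$.
The {\em covering radius} $\mu(\Gamma)$ is the least $\theta>0$ such that $\theta\Gamma+M=M_\rr$.
If $\theta>\mu(\Gamma)$, then every translate of $\theta\Gamma$ has an interior lattice point.
The flatness constant $\Flt(n)$ is the supremum of $\min_{\ell\neq 0}w_\ell(\Gamma)$ over the convex bodies with no interior lattice point.
Taking products with long intervals shows that $\Flt(n-1)\leq\Flt(n)$.
Some translate of $\mu(\Gamma)\Gamma$ has no interior lattice point.
So, for every convex body $\Gamma$, there is a primitive $\ell\in M^\vee$ with
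\begin{equation}
\label{eq:flat}
\mu(\Gamma)\,w_\ell(\Gamma)\leq\Flt(n).
\end{equation}

\begin{theorem}[{\cite[Theorem 1.1]{WX26}}]
\label{thm:flatness}
For all $n\geq 1$, we have $\Flt(n)\leq 2n/(n+1)^{1/n}$.
\end{theorem}

\begin{definition}
A finite set $A\subset M$ is {\em rigid} if $A-A$ generates $M$ and every function $\phi\colon A\to\rr$ satisfying
\begin{equation}
\label{eq:freiman}
\phi(a)+\phi(b)=\phi(a')+\phi(b')\quad\text{whenever}\quad a+b=a'+b'
\end{equation}
is the restriction of an affine function on $M_\rr$.
\end{definition}

The functions satisfying~\eqref{eq:freiman} are the Freiman homomorphisms of additive combinatorics, see~\cite[\S 5.3]{TV06}.

\begin{remark}
\label{rem:dual}
Let $A$ be rigid with $0\in A$.
Let $(e_a)$ be the standard basis of $\zz^A$, and for $c\in\zz^A$ put $\bar c:=\sum c_aa\in M$.
If $\bar c=0$, then a positive multiple of $c$ is an integral combination of $e_0$ and of the vectors $e_a+e_b-e_{a'}-e_{b'}$ with $a+b=a'+b'$.
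Indeed, a function on $A$ which annihilates all these vectors is linear, so it annihilates $c$.
\end{remark}

\begin{lemma}
\label{lem:convex}
Let $\Gamma$ be a convex body and let $A^\circ:=M\cap\inte\Gamma$.
\begin{enumerate}
\item If $\mu(\Gamma)<\theta<\frac12$, then $(1-2\theta)\Gamma\preceq\conv(A^\circ)$.
\item If $\mu(\Gamma)<\frac17$, then every set $A\subset M$ with $A^\circ\subset A\preceq\frac87\Gamma$ is rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use randomized rounding.
Choose a Borel set $\Phi\subset\theta\inte\Gamma$ containing exactly one point of each class of $M_\rr/M$, and normalize the Lebesgue measure so that $\Phi$ has volume one.
For $z\in M_\rr$, let $[z]$ be the unique lattice point of $z+\Phi$.
Then $[z+m]=[z]+m$ for $m\in M$.
Put $\Gamma_1:=(1-2\theta)\Gamma$.
If $y\in\Gamma_1$ and $z\in y+\Phi$, then $[z]\in y+\Phi+\Phi\subset\inte\Gamma$, so $[z]\in A^\circ$.
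The function $[z]-z$ is $M$-periodic and $y+\Phi$ is a fundamental domain.
Hence
\[
\int_{y+\Phi}[z]\,dz=y+\beta
\]
for a vector $\beta$ independent of $y$.
Thus $\Gamma_1+\beta\subset\conv(A^\circ)$.

(2) Keep the above notation with $\theta=\frac17$, and let $\|\cdot\|$ be the norm with unit ball $\Gamma-\Gamma$.
Call $m\in M$ {\em short} if $\|m\|<\frac57$.
For short $m$ there is $y$ with $y,y+m\in\inte\Gamma_1$, and then $m=[z+m]-[z]\in A-A$ for $z\in y+\Phi$.
The open sets $m+\theta\inte\Gamma$, for $m\in M$, cover the connected space $M_\rr$, and two of them meet only if they differ by a short vector.
So the short vectors generate $M$, and so does $A-A$.

Let $\phi$ satisfy~\eqref{eq:freiman}.
Then $\delta(a-b):=\phi(a)-\phi(b)$ is a well-defined function on $A-A$.
For $y\in\Gamma_1$, put $\Lambda(y):=\int_{y+\Phi}\phi([z])\,dz$.
If $y,y+h\in\Gamma_1$, then
\begin{equation}
\label{eq:increment}
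\Lambda(y+h)-\Lambda(y)=\int_{y+\Phi}\delta([z+h]-[z])\,dz.
\end{equation}
The integrand is $M$-periodic, so this number depends only on $h$.
Therefore the bounded function $\Lambda$ preserves midpoints, and it is affine on $\inte\Gamma_1$.
Let $\Lambda_0$ be its linear part.
Taking $h=m$ short in~\eqref{eq:increment} gives $\delta(m)=\Lambda_0(m)$.
To conclude that $\phi-\Lambda_0$ is constant, it suffices to join any two points of $A$ by a chain in $A$ with short steps.

For $y\in\Gamma$, the set $(1-\theta)y+\theta\inte\Gamma$ contains a lattice point.
So every point of $\Gamma$ is at distance less than $\frac17$ from $A^\circ$.
Subdividing a segment finely, we obtain the required chain between any two points of $A^\circ$.
Now let $\Gamma_2\supset A$ be a translate of $\frac87\Gamma$.
We can write $\Gamma_2=(\Gamma_1+\beta)+\Gamma_3$, where $\Gamma_3$ is a translate of $\frac37\Gamma$.
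Since $\Gamma_1+\beta\subset\conv(A^\circ)\subset\Gamma_2$, comparing support functions shows that $0\in\Gamma_3$.
Hence every point of $A$ is within distance $\frac37$ of $\Gamma_1+\beta\subset\Gamma$, and so within distance $\frac47$ of $A^\circ$.
\end{proof}

\subsection{Full valuations}
Let $F$ be the function field of an $n$-dimensional variety.
All valuations are trivial on $\kk$.
Abhyankar's inequality says that the rational rank of the value group plus the transcendence degree of the residue field is at most $n$.
If equality holds, then both the value group and the residue field are finitely generated, see~\cite[Ch.~VI, \S 10.3]{Bbk}.

\begin{definition}
A {\em full valuation} of $F$ is a surjective valuation $\nu\colon F^\ast\to M$, where $M$ is a totally ordered group isomorphic, as a group, to $\zz^n$.
\end{definition}

The residue field of a full valuation is $\kk$.
Hence its center on a projective model is a closed point, and the set $\nu(U)$ of values of the non-zero elements of a subspace $U\subset F$ has exactly $\dim U$ elements.

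Let $X'$ be a smooth projective model of $F$ and let $B$ be a reduced simple normal crossing divisor on it.
We say that $(X',B)$ is {\em adapted} to $\nu$ if the center of $\nu$ lies on $n$ components of $B$, and the values of their local equations $z_1,\dots,z_n$ form a basis of $M$.
This holds as soon as $B$ contains the zeros and poles of some functions whose values generate $M$.
Indeed, near the center such functions are units times Laurent monomials in the local equations of the components of $B$.

Using an adapted model, we extend $\nu$ to non-zero rational $n$-forms by
\[
\nu(h\dlog z):=\nu(h),\qquad\text{where}\quad \dlog z:=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}.
\]
If $z'_1,\dots,z'_n$ are units times Laurent monomials in the $z_i$, with values forming a basis of $M$, then $\dlog z'$ is a unit times $\dlog z$.
Passing to a common resolution, we see that the definition does not depend on the model.

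\subsection{Newton--Okounkov bodies}
Let $X$ be a smooth projective model of $F$ and let $L$ be a divisor on $X$.
We view $H^0(X,L)$ as a space of rational functions and $H^0(X,\omega_X(L))$ as a space of rational $n$-forms.

A {\em $\qq$-section} of a $\qq$-divisor $L$ is an element $f\in F^\ast\otimes\qq$, written multiplicatively, such that $\ddiv f+L\geq 0$.
For a full valuation $\nu$, the {\em Newton--Okounkov body} $\Delta_\nu(L)\subset M_\rr$ is the closure of the set of values of the $\qq$-sections of $L$.
If $L$ is big, then it is a convex body, see~\cite{LM09,KK12,Bou14}.
The following properties are immediate from the definition.
\begin{itemize}
\item The values of $\qq$-sections are closed under rational convex combinations. So every rational interior point of $\Delta_\nu(L)$ is such a value.
\item We have $\Delta_\nu(cL)=c\Delta_\nu(L)$ for rational $c>0$.
\item If $L'-L$ is $\qq$-linearly equivalent to an effective divisor, then $\Delta_\nu(L)\preceq\Delta_\nu(L')$.
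\end{itemize}

\subsection{Finite group actions}
By equivariant resolution, a finite group of automorphisms of $F$ acts biregularly on some smooth projective model.
We need the following fixed point theorem.
It is the case $\chi(X,\oo_X)=1$ of~\cite[Proposition 8]{KZ24}.
For $p>n+1$, it follows from~\cite{Hau19}, as observed in~\cite{Xu20}.

\begin{theorem}
\label{thm:fixed}
Let a finite abelian $p$-group act on a smooth projective rationally connected variety of dimension $n$.
Then a subgroup of index at most $p^{n/(p-1)}$ has a fixed point.
In particular, if $p>n+1$, then the whole group has a fixed point.
\end{theorem}

\begin{lemma}
\label{lem:characters}
Let $G_0\simeq(\zz/N)^n$ act faithfully on $F$.
Let $\nu\colon F^\ast\to M$ be a $G_0$-invariant full valuation such that every $m\in M$ is the value of an eigenfunction.
There is a homomorphism $m\mapsto\chi_m$ from $M$ onto the character group of $G_0$, with kernel $NM$, such that
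\[
g(f)=cf,\quad g\in G_0,\ f\in F^\ast,\ c\in\kk^\ast
\qquad\Longrightarrow\qquad c=\chi_{\nu(f)}(g).
\]
\end{lemma}

\begin{proof}
Let $\chi_m$ be the character of an eigenfunction $f_m$ of value $m$.
If $\nu(f)=m$ and $g(f)=cf$, then $g$ multiplies the unit $f/f_m$ by $c/\chi_m(g)$.
As $g$ acts trivially on the residue field, $c=\chi_m(g)$.
This also shows that $m\mapsto\chi_m$ is a well-defined homomorphism.
It is surjective because every character occurs in $F$, by the normal basis theorem.
Its kernel contains $NM$ and has index $N^n$.
\end{proof}

\section{Lattice points and adjoint forms}
\label{sec:adjoint}

No group action appears in this section.
The method is the classical one of lifting sections from a log canonical center by a vanishing theorem, see~\cite[\S 10.4]{Laz04}.
For earlier links between Newton--Okounkov bodies, adjoint linear series and the geometry of numbers, see~\cite{Ito13,KL17,AI20}.

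\subsection{Forms with prescribed value}

\begin{proposition}
\label{prop:interpolation}
Let $L$ be a big integral divisor on a smooth projective variety $X$.
Let $\nu\colon\kk(X)^\ast\to M$ and $\nu'$ be full valuations, possibly equal.
Let $f$ be a $\qq$-section of $L$ with $\nu(f)\in M\cap\inte\Delta_\nu(L)$.
Then there is a non-zero $\eta\in H^0(X,\omega_X(L))$ such that
\[
\nu(\eta)=\nu(f)\quad\text{and}\quad\nu'(\eta)\geq\nu'(f).
\]
In particular, $M\cap\inte\Delta_\nu(L)\subset\nu(H^0(X,\omega_X(L)))$.
\end{proposition}

\begin{proof}
Let $n=\dim X$ and $D:=\ddiv f+L\geq 0$.
For a $\qq$-divisor $\Xi$ on a smooth projective model, let $\nu(\Xi)\in M_\qq$ be the value of a local equation of $\Xi$ at the center of $\nu$.
Thus $\nu(D)\in M$.

\medskip\noindent
{\it Step 1.} We find an effective divisor $D'$ on a resolution which agrees with $D$ near the center of $\nu$ and for which $L-D'$ is ample.

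\smallskip
By assumption, $\nu(D)$ is interior to a simplex whose vertices are the values of $n+1$ effective divisors $\qq$-linearly equivalent to $L$.
Since $L$ is big, it is $\qq$-linearly equivalent to the sum of an ample and an effective $\qq$-divisor.
Mixing a small multiple of this decomposition into the $n+1$ divisors, we get an ample $\qq$-divisor $H$ and effective $\qq$-divisors $\Xi_0,\dots,\Xi_n\sim_\qq L-H$ such that $\nu(D)$ is interior to the simplex with vertices $\nu(\Xi_i)$.

Take a log resolution $X'\to X$ and a divisor $B$ such that $(X',B)$ is adapted to both $\nu$ and $\nu'$, and $B$ contains the exceptional locus and the preimages of the supports of $D$ and the $\Xi_i$.
We use the same letters for divisors and their pullbacks.
Let $x\in X'$ be the center of $\nu$.
Let $Z_1,\dots,Z_n$ be the components of $B$ through $x$, with local equations $z_i$, and put $Z:=\sum Z_i$.
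For a divisor $\Xi$ supported on $B$, the coefficients of $\Xi$ along the $Z_i$ are the coordinates of $\nu(\Xi)$ in the basis $\nu(z_i)$.
The simplex above lies in the non-negative orthant, so the coefficients of $D$ along the $Z_i$ are positive integers.

Choose an effective exceptional divisor $E$ such that $H-\delta E$ is ample on $X'$ for all small $\delta>0$.
For small rational $\delta$, there is a rational convex combination $\Xi$ of the $\Xi_i$ with $\nu(\Xi)=\nu(D)-\delta\nu(E)$.
Then $D':=\Xi+\delta E$ is as required.

\medskip\noindent
{\it Step 2.} We lift a section from the point $x$.

\smallskip
For a small rational $\epsilon>0$, put $D_\epsilon:=(1-\epsilon)D+\epsilon D'$.
Then $L-D_\epsilon$ is ample, and no $Z_i$ appears in the fractional part $\{D_\epsilon\}$.
Consider the integral divisor
\[
P:=K_{X'}+Z+L-\lfloor D_\epsilon\rfloor=K_{X'}+Z+\{D_\epsilon\}+(L-D_\epsilon).
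\]
Moving a small multiple of $Z-Z_1$ into the ample part, we get $H^1(X',P-Z_1)=0$ from the Kawamata--Viehweg vanishing theorem.
By adjunction, the same argument applies on $Z_1$, then on $Z_1\cap Z_2$, and so on.
Hence $P$ has a section which does not vanish at $x$.
In other words, there is a rational form $\eta$ with
\[
\ddiv\eta+Z+L\geq\lfloor D_\epsilon\rfloor,
\]
and equality holds near $x$.

Since $\lfloor D_\epsilon\rfloor\geq Z$, we have $\eta\in H^0(X',\omega_{X'}(L))=H^0(X,\omega_X(L))$.
Near $x$, we have $\ddiv\eta+Z=\ddiv f$, so $\nu(\eta)=\nu(f)$.
Finally, $\lfloor D_\epsilon\rfloor+B-Z\geq D$ when $\epsilon$ is small.
Thus $\ddiv\eta+B\geq\ddiv f$ on $X'$.
Reading this at the center of $\nu'$ gives $\nu'(\eta)\geq\nu'(f)$.
\end{proof}

\subsection{A criterion for birationality}

\begin{lemma}
\label{lem:birational}
Let $L$ be a big integral divisor on a smooth projective variety $X$ such that $L-K_X$ is big.
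Let $\nu\colon\kk(X)^\ast\to M$ be a full valuation and let $V:=H^0(X,\omega_X(L))$.
Assume that $\nu(V)-\nu(V)$ generates $M$ and that $\mu(\conv\nu(V))<\frac12$.
Then $V$ defines a birational map onto its image.
\end{lemma}

\begin{proof}
Put $F:=\kk(X)$, fix $0\neq\omega\in V$, and let $F_1\subset F$ be the subfield generated by $V/\omega$.
Then $\nu(F_1^\ast)=M$.
So $F/F_1$ is finite, and both the ramification index and the residue degree of $\nu$ over $F_1$ are one.
Assume that $F\neq F_1$.
In residue characteristic zero, the fundamental equality $\sum e_if_i=[F:F_1]$ holds, see~\cite[Ch.~VI, \S 12]{ZS60}.
Hence $\nu|_{F_1}$ has a second extension $\nu'\neq\nu$ to $F$.
It is a full valuation whose value group contains $M$ and is contained in $M_\qq$.
Put $\delta:=\nu'(\omega)-\nu(\omega)$.
Then $\nu'(\eta)-\nu(\eta)=\delta$ for all non-zero $\eta\in V$.

Let $\Pi:=\conv\nu(V/\omega)$ and let $h$ be any $\qq$-section of the big divisor $\Xi:=\frac12(L-\ddiv\omega)$.
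For each rational point $b\in\Pi$, a product of rational powers of elements of $V/\omega$ gives a $\qq$-section $g_b$ of $\ddiv\omega+L$ with $\nu(g_b)=\nu'(g_b)=b$.
Then $g_b^{1/2}h$ is a $\qq$-section of $L$.
It follows that
\[
\tfrac12\Pi+\nu(h)\subset\Delta_\nu(L)
\quad\text{and}\quad
\tfrac12\Pi+\nu'(h)\subset\Delta_{\nu'}(L).
\]
As $\mu(\Pi)<\frac12$, we can choose $b\in\inte\Pi$ with $\frac12b+\nu(h)\in M$.
Proposition~\ref{prop:interpolation}, applied to $g_b^{1/2}h$, gives $\delta\geq\nu'(h)-\nu(h)$.
Exchanging the roles of $\nu$ and $\nu'$ gives the opposite inequality.
So $\nu'-\nu$ is constant on the $\qq$-sections of $\Xi$.
Since $\Xi$ is big, every element of $F^\ast$ has a positive rational power which is a quotient of two such $\qq$-sections.
Thus $\nu'=\nu$, a contradiction.
\end{proof}

\subsection{Adjoint forms in one more dimension}
The point of the next lemma is that the number three does not depend on $n$.

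\begin{lemma}
\label{lem:three}
Let $M$ be a totally ordered lattice of rank $n$.
Let $A\subset M$ be a rigid set containing $0$, whose convex hull has an interior lattice point.
Let $F'$ be a field of transcendence degree $n+1$ over $\kk$, generated by non-zero elements $y_a$, $a\in A$, with $y_0=1$.
Assume that there is a valuation $\nu_1\colon F'^\ast\to M$ with $\nu_1(y_a)=a$ for all $a$.
Then there is a non-zero rational $(n+1)$-form $\eta$ on $F'$ such that
\begin{equation}
\label{eq:three}
\ord_E(\eta)\geq 3\min_{a\in A}\ord_E(y_a)
\end{equation}
for every prime divisor $E$ on a smooth model of a finite extension of $F'$.
\end{lemma}

\begin{proof}
{\it Step 1.} We construct a full valuation $\nu'$ of $F'$, whose value group contains $M\oplus\zz$, such that $\nu'(y_a)=(a,\phi(a))$ for a function $\phi\colon A\to\zz$ which is not affine.

\smallskip
Choose a homomorphism $c\colon M\to\zz^A$ with $\overline{c(m)}=m$.
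Put $\xi^m:=\prod_a y_a^{c(m)_a}$ and $h_a:=y_a\xi^{-a}$.
Then $\nu_1(h_a)=0$, $h_0=1$, and
\begin{equation}
\label{eq:h}
\prod_{a\in A}h_a^{c(m)_a}=1\quad\text{for all }m\in M.
\end{equation}
The $\xi^m$ generate a subfield $F_1$ of transcendence degree $n$, on which $\nu_1$ is a full valuation.
Let $\oo\subset F_1$ be its valuation ring, with maximal ideal $\mathfrak m$ and residue field $\kk$.
Put $S:=\oo[h_a^{\pm1}:a\in A]\subset F'$.
As $S$ lies in the valuation ring of $\nu_1$, we have $S/\mathfrak mS\neq 0$.
The generic fiber $S\otimes_\oo F_1$ has fraction field $F'$, so it has dimension one.
For a domain of finite type over a valuation ring contained in it, a non-empty special fiber has the same dimension as the generic fiber~\cite[Tag 00QK]{Stacks}.
Hence there is a prime ideal $\mathfrak p\supset\mathfrak mS$ with $\dim S/\mathfrak p=1$.

Let $v$ be a valuation of $F'$ whose ring dominates $S_{\mathfrak p}$.
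It restricts to $\nu_1$ on $F_1$, and its residue field contains $S/\mathfrak p$.
So equality holds in Abhyankar's inequality.
The value group of $v$ is therefore a lattice of rank $n$, and its residue field is the function field of a smooth projective curve $C$.
The $h_a$ are units for $v$.
Their residues $\bar h_a$ and the inverses of these generate $S/\mathfrak p$, so they are not all constant.
Choose a point $q\in C$ at which some $\bar h_a$ vanishes, and put $\phi(a):=\ord_q(\bar h_a)$.

The composite $\nu'$ of $v$ with $\ord_q$ is a full valuation of $F'$.
The values $\nu'(\xi^m)$ and the value group of $\ord_q$ generate a subgroup $M\oplus\zz$ of its value group, in which $\nu'(y_a)=(a,\phi(a))$.
Suppose that $\phi$ is affine.
Then it is linear, as $\phi(0)=0$, and~\eqref{eq:h} gives $\phi(m)=0$ for all $m\in M$.
This contradicts the choice of $q$.

\medskip\noindent
{\it Step 2.} We show that $3Q$ has an interior lattice point, where $Q$ is the convex hull of the points $(a,\phi(a))$.

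\smallskip
Since $\phi$ is not affine, $Q$ has dimension $n+1$.
Since $A$ is rigid, there is a relation $a+b=a'+b'$ in $A$ with $\phi(a)+\phi(b)\neq\phi(a')+\phi(b')$.
So $2Q$ contains a segment $I=\{a+b\}\times[j,j+1]$.
Let $m$ be an interior lattice point of $\conv(A)$, and choose $r\in\rr$ with $(m,r)\in\inte Q$.
The segment $I+(m,r)$ lies in the interior of $3Q$ and contains a point of $M\oplus\zz$.

\medskip\noindent
{\it Step 3.} We construct $\eta$.

\smallskip
Let $Y$ be a smooth projective model of $F'$ on which the $y_a$ define a morphism to projective space.
Let $H$ be the pullback of the hyperplane $y_0=0$.
Then $H$ is big, and the $y_a$ are sections generating $\oo_Y(H)$.
In particular, $3Q\subset\Delta_{\nu'}(3H)$.
By Step~2 and Proposition~\ref{prop:interpolation}, there is a non-zero $\eta\in H^0(Y,\omega_Y(3H))$.
Regular forms pull back to regular forms, and the pullback of $H$ has coefficient $-\min_a\ord_E(y_a)$ along $E$.
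This gives~\eqref{eq:three}.
\end{proof}

\section{A thin linear system}
\label{sec:thin}

From here to the end of \S\ref{subsec:torus}, we work in the following setting.

\begin{assumption}
\label{assumption}
The variety $X$ and the groups $G_0\subset G$ are as in Theorem~\ref{thm:general}, and $X$ is uniruled.
We put $F:=\kk(X)$.
At a fixed point of $G_0$, we choose local parameters which are $G_0$-eigenfunctions.
The lexicographically least exponent of the Taylor expansion then defines a $G_0$-invariant full valuation $\nu_0\colon F^\ast\to M$.
We write $\chi_m$ for the characters given by Lemma~\ref{lem:characters}.
\end{assumption}

The next lemma is the only place where the construction of the torus action uses uniruledness.

\begin{lemma}
\label{lem:divisor}
There are a $G$-invariant big integral divisor $L$ on $X$ and a primitive $\ell\in M^\vee$ such that
\begin{enumerate}
\item $L-100K_X$ is big;
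\item $\mu(\Delta_{\nu_0}(L))<\frac17$; and,
\item $w_\ell(\Delta_{\nu_0}(L))\leq 9\Flt(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_X$ be the divisor of a $G$-invariant rational $n$-form, and let $H$ be a $G$-invariant ample divisor with $H+100K_X$ ample.
As $X$ is uniruled, $K_X$ is not pseudo-effective.
So there is a largest integer $j$ for which $L_0:=H+jK_X$ is big, and $j\geq 100$.
Then $K_X+L_0$ is not big, while $L_0-100K_X$ is big by convexity of the big cone.

Put $\mu_0:=\mu(\Delta_{\nu_0}(L_0))$.
Suppose that $\mu_0<\frac12$.
By Lemma~\ref{lem:convex}(1) and Proposition~\ref{prop:interpolation}, the values of $H^0(X,\omega_X(L_0))$ affinely span $M_\rr$.
Functions with linearly independent values are algebraically independent, so $K_X+L_0$ is big, a contradiction.
Hence $\mu_0\geq\frac12$, and the integer $k:=\lfloor 7\mu_0\rfloor+1$ satisfies $7\mu_0<k\leq 9\mu_0$.
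The divisor $L:=kL_0$ satisfies (1), and the covering radius of its body is $\mu_0/k\in[\frac19,\frac17)$.
We conclude by~\eqref{eq:flat}.
\end{proof}

By Lemma~\ref{lem:divisor}(1), for every full valuation $\nu$ and all positive integers $i,j$, we have
\begin{equation}
\label{eq:absorb}
\Delta_\nu(iK_X+jL)\preceq\left(j+\tfrac{i}{100}\right)\Delta_\nu(L).
\end{equation}

\begin{construction}
\label{constr}
The space $V:=H^0(X,\omega_X(L))$ is $G$-invariant, and it is non-zero by Proposition~\ref{prop:interpolation}.
The valuation $\nu_0$ defines a $G_0$-invariant complete flag in $V$.
So $V$ has a basis of $G_0$-eigenforms with distinct values.
Let $\omega$ be one of them and put
\[
D:=\ddiv\omega+L\sim K_X+L.
\]
Dividing the basis by $\omega$, we obtain a basis $(f_a)_{a\in A}$ of $H^0(X,D)$ indexed by a finite set $A\subset M$, where
\[
\nu_0(f_a)=a,\qquad f_0=1,
\]
and $f_a$ is a $G_0$-eigenfunction with character $\chi_a$.
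For $c\in\zz^A$, we write $f^c:=\prod f_a^{c_a}$.
We put $\Pi:=\conv(A)$ and $w:=w_\ell(\Pi)$.
\end{construction}

\begin{lemma}
\label{lem:thin}
The set $A$ is rigid, $V$ defines a birational map onto its image, and
\begin{equation}
\label{eq:thin}
\mu(\Pi)<\tfrac15,\qquad N\geq\tfrac{11}{2}\,w.
\end{equation}
In particular, $D$ is big.
\end{lemma}

\begin{proof}
Let $\Gamma:=\Delta_{\nu_0}(L)-\nu_0(\omega)$.
By Proposition~\ref{prop:interpolation} and~\eqref{eq:absorb},
\[
M\cap\inte\Gamma\subset A\subset\Delta_{\nu_0}(D)\preceq 1.01\,\Gamma.
\]
Lemma~\ref{lem:convex} shows that $A$ is rigid and that $\frac57\Gamma\preceq\Pi$.
Hence $\mu(\Pi)\leq\frac75\mu(\Gamma)<\frac15$.
Moreover, $w\leq 9.09\Flt(n)$, so $\frac{11}{2}w\leq 50\Flt(n)\leq N$.
Finally, $L-K_X$ is a convex combination of the big divisors $L$ and $L-100K_X$.
So Lemma~\ref{lem:birational} applies.
\end{proof}

We now forget the order on $M$.
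A full valuation $\nu\colon F^\ast\to M$, for any total order on the group $M$, is called {\em compatible} if $\nu(f_a)=a$ for all $a\in A$.
Since $A$ generates $M$, Lemma~\ref{lem:characters} applies to every $G_0$-invariant compatible valuation, with the same characters $\chi_m$.
The next lemma bounds the bodies of all compatible valuations by the single polytope $\Pi$.
It prevents errors from accumulating when we change the valuation many times.

\begin{lemma}
\label{lem:compare}
For every compatible valuation $\nu$, we have
\[
\Delta_\nu(D)\preceq\tfrac74\,\Pi
\qquad\text{and}\qquad
\Delta_\nu(K_X+3D)\preceq\tfrac{21}{4}\,\Pi.
\]
\end{lemma}

\begin{proof}
Put $\Gamma:=\Delta_\nu(L)$.
By~\eqref{eq:absorb}, $\Pi\subset\Delta_\nu(D)\preceq 1.01\,\Gamma$.
Hence $\mu(\Gamma)\leq 1.01\,\mu(\Pi)<0.202$.
The $f_a$ have distinct values, so $\nu(V)=A+\nu(\omega)$.
This set contains $M\cap\inte\Gamma$ by Proposition~\ref{prop:interpolation}.
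Lemma~\ref{lem:convex}(1) now gives $0.596\,\Gamma\preceq\Pi$, and so $\Gamma\preceq 1.7\,\Pi$.
As $K_X+3D\sim 4K_X+3L$, the statement follows from~\eqref{eq:absorb} and the inequalities $1.01\cdot 1.7<\frac74$ and $3.04\cdot 1.7<\frac{21}{4}$.
\end{proof}

\section{Crossing walls}
\label{sec:walls}

The function $\ell\circ\nu_0$ need not be a valuation.
In this section, we find another fixed point at which this defect disappears.
Passing between the valuations of adjacent cones is in the spirit of the wall-crossing for Newton--Okounkov bodies of~\cite{EH22}, although we use no result from that paper.

Fix a $G_0$-equivariant projective resolution $X'\to X$ and a $G_0$-invariant reduced simple normal crossing divisor $B$ on $X'$ containing the zeros and poles of all the $f_a$.

\begin{definition}
\label{def:monomial}
A $G_0$-fixed point $x\in X'$ is a {\em monomial point} if it lies on $n$ components $Z_1,\dots,Z_n$ of $B$, and there is a basis $u_1,\dots,u_n$ of $M^\vee$ such that
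\[
\ord_{Z_i}(f_a)=u_i(a)\quad\text{for all $i$ and all $a\in A$}.
\]
We denote by $\sigma_x\subset M^\vee_\rr$ the cone spanned by the $u_i$, and by $m_1,\dots,m_n$ the dual basis of $M$.
\end{definition}

There are finitely many monomial points.
The center of $\nu_0$ is one of them, because $(X',B)$ is adapted to $\nu_0$.

\begin{remark}
\label{rem:orders}
Let $x$ be a monomial point.
Choose $c_i\in\zz^A$ with $\bar c_i=m_i$ and put $z_i:=f^{c_i}$.
Then $z_i$ is both an eigenfunction and a local equation of $Z_i$ at $x$.
In particular, $Z_i$ and $\dlog z$ are $G_0$-invariant.
Near $x$, the function $f_a$ is a unit times $\prod z_i^{u_i(a)}$.

Take any total order on the group $M$ for which all the $m_i$ are positive.
Give the monomial $\prod z_i^{k_i}$ the value $\sum k_im_i$, and give a non-zero element of $\oo_{X',x}$ the least value of a monomial in its Taylor expansion.
This defines a $G_0$-invariant compatible valuation centered at $x$.
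\end{remark}

\begin{lemma}
\label{lem:wall}
Let $x$ be a monomial point with $\ell(m_n)\neq 0$.
Then there is a monomial point $x'$ whose cone is spanned by $u_1,\dots,u_{n-1}$ and a vector $u_n'$ with $u_n'(m_n)=-1$.
\end{lemma}

\begin{proof}
Let $C$ be the component of $Z_1\cap\dots\cap Z_{n-1}$ through $x$; if $n=1$, then $C=X'$.
It is a $G_0$-invariant smooth projective curve.
Order $M$ lexicographically by $(u_1,\dots,u_n)$, and let $\nu$ be the valuation given by Remark~\ref{rem:orders}.
If $h$ is a unit at the generic point of $C$, then
\begin{equation}
\label{eq:curve}
\nu(h)=\ord_x(h|_C)\,m_n.
\end{equation}

\medskip\noindent
{\it Step 1.} We show that $f^c|_C$ is constant whenever $\bar c=0$.

\smallskip
Such a function $f^c$ is a unit at $x$.
By Remark~\ref{rem:dual}, it suffices to treat $h=f_af_b/(f_{a'}f_{b'})$ with $a+b=a'+b'$.
This function is $G_0$-invariant.
Suppose that $h|_C$ is not constant.
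By~\eqref{eq:curve}, $\nu(h-h(x))=jm_n$ with $j>0$.
As $h-h(x)$ is invariant, $N$ divides $j$ by Lemma~\ref{lem:characters}.
The functions
\[
f_{a'}f_{b'}\quad\text{and}\quad f_af_b-h(x)f_{a'}f_{b'}
\]
lie in $H^0(X,2D)$, and their values differ by $jm_n$.
Lemma~\ref{lem:compare} gives
\[
N\leq|\ell(jm_n)|\leq w_\ell(\Delta_\nu(2D))\leq\tfrac72\,w,
\]
which contradicts~\eqref{eq:thin}.

\medskip\noindent
{\it Step 2.} We show that $\tau:=z_n|_C$ is an isomorphism $C\to\pp^1$.

\smallskip
The function $\tau$ has a simple zero at $x$.
Let $e\geq 1$ be its degree.
Let $\rho$ be the largest real number with $\rho m_n\in\Pi-\Pi$; it is positive and rational.
Write $\rho m_n$ as a rational convex combination of elements of $A-A$ and clear denominators.
We obtain a positive integer $k$ such that $d:=k\rho$ is an integer, and two products $P_0,P_1$ of $k$ of the functions $f_a$ with $\nu(P_1/P_0)=dm_n$.
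By Step~1, $\psi:=(P_1/P_0)|_C$ is a non-zero constant multiple of $\tau^d$.
So $[\kk(C):\kk(\psi)]=ed$.

Choose $h_1,\dots,h_{ed}\in\oo_{X',C}$ which restrict to a basis of $\kk(C)$ over $\kk(\psi)$.
As $D$ is big, there are a positive integer $r$ and $g\in F^\ast$ with $gh_i\in H^0(X,rD)$ for all $i$.
For $q\geq 1$, let $U_q$ be the span of the functions
\[
h_i\,(P_1/P_0)^j,\qquad 1\leq i\leq ed,\quad 0\leq j\leq q.
\]
Their restrictions to $C$ are linearly independent.
By~\eqref{eq:curve}, $\nu(U_q)$ consists of $ed(q+1)$ distinct integral multiples of $m_n$.
On the other hand, $gP_0^qU_q\subset H^0(X,(r+qk)D)$.
Lemma~\ref{lem:compare} and the definition of $\rho$ yield
\[
ed(q+1)-1\leq\tfrac74(r+qk)\rho.
\]
Letting $q\to\infty$, we obtain $e\leq\frac74$.
Hence $e=1$.

\medskip\noindent
{\it Step 3.} We show that the pole $x'\in C$ of $\tau$ is the required point.

\smallskip
Since $\tau$ is an eigenfunction, its unique pole is fixed by $G_0$.
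The function $z_n$ is a unit outside $B$ and has order zero along $Z_1,\dots,Z_{n-1}$.
So $x'$ lies on a further component $Z_n'$ of $B$, which is transversal to $C$.
If $\bar c\in\zz m_n$, then $f^c$ has order zero along $Z_1,\dots,Z_{n-1}$, and therefore
\[
\ord_{Z_n'}(f^c)=\ord_{x'}(f^c|_C).
\]
By Step~1, this number is zero if $\bar c=0$.
Hence there is $u_n'\in M^\vee$ with $\ord_{Z_n'}(f^c)=u_n'(\bar c)$ for all $c\in\zz^A$.
By Step~2, $u_n'(m_n)=\ord_{x'}(\tau)=-1$.
In particular, $u_1,\dots,u_{n-1},u_n'$ is a basis of $M^\vee$.
\end{proof}

\begin{proposition}
\label{prop:cone}
There is a monomial point $x$ with $\ell\in\sigma_x$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the union of the cones of all the monomial points.
Choose a general interior point $u$ of one of these cones.
Then the line $u+\rr\ell$ meets no face of codimension at least two of any $\sigma_x$, and it is not contained in the span of any facet.

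Suppose that the closed set $\{s\geq 0:u+s\ell\in\Sigma\}$ is bounded, and let $s_0$ be its maximum.
The point $u+s_0\ell$ lies in some $\sigma_x$, but not in its interior.
After renumbering, it lies in the relative interior of the facet spanned by $u_1,\dots,u_{n-1}$.
As the line is not contained in the span of this facet, $\ell(m_n)\neq 0$.
Let $x'$ be given by Lemma~\ref{lem:wall}.
Then $\sigma_x\cup\sigma_{x'}$ is a neighborhood of $u+s_0\ell$, contradicting the choice of $s_0$.

Thus one of the finitely many closed cones $\sigma_x$ contains $u+s\ell$ for arbitrarily large $s$.
This cone contains $\ell$.
\end{proof}

\section{Proof of the main results}
\label{sec:proofs}

\subsection{The torus action}
\label{subsec:torus}
Let $X_V\subset\pp(V^\vee)$ be the closure of the image of $X$.
By Lemma~\ref{lem:thin}, it is $G$-equivariantly birational to $X$.
Let $\gm$ act on $\pp(V^\vee)$ so that the homogeneous coordinate $f_a\omega$ has weight $\ell(a)$.

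Fix a primitive $N$-th root of unity $\zeta$.
By Lemma~\ref{lem:characters}, there is an element $\gamma\in G_0$ with $\chi_m(\gamma)=\zeta^{\ell(m)}$ for all $m\in M$.

\begin{proposition}
\label{prop:torus}
This action of $\gm$ commutes with $G$ and preserves $X_V$.
\end{proposition}

\begin{proof}
As $w<N$, distinct weights $\ell(a)$ are distinct modulo $N$.
So the weight spaces of $\gm$ in $V$ are exactly the eigenspaces of $\gamma$.
They are preserved by the abelian group $G$, which proves the first assertion.

Let $t$ be the coordinate of $\gm$ and put $y_a:=f_at^{\ell(a)}\in F(t)$.
The closure of $\gm\cdot X_V$ is an irreducible variety with function field $F':=\kk(y_a:a\in A)$.
Suppose that it is different from $X_V$.
Then $F'$ has transcendence degree $n+1$, and $F(t)$ is finite over $F'$.
The valuation of $F(t)$ given by $\sum h_jt^j\mapsto\min_j\nu_0(h_j)$ takes the value $a$ on $y_a$.
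By Lemmas~\ref{lem:thin} and~\ref{lem:three}, there is a non-zero $(n+1)$-form $\eta$ on $F'$ satisfying~\eqref{eq:three}.

Let $x$ be a monomial point with $\ell\in\sigma_x$, as in Proposition~\ref{prop:cone}, so that $\ell(m_i)\geq 0$ for all $i$.
Order $M$ lexicographically by $(\ell,u_1,\dots,u_n)$, and let $\nu$ be the valuation given by Remark~\ref{rem:orders}.
Then $\ell\circ\nu$ is the monomial valuation with weights $\ell(m_i)$ in the coordinates $z_i$.
Let $a_0\in A$ be a point where $\ell$ is minimal.

\medskip\noindent
{\it Step 1.} We expand $\eta$ in powers of $t$.

\smallskip
Apply~\eqref{eq:three} to the prime divisors of $X\times\gm$.
Since $f_a\in H^0(X,D)$, the poles of $\eta$ on $X\times\gm$ are bounded by $3D\times\gm$.
So $\eta$ is a finite sum
\[
\eta=\sum_j t^j\,\eta_j\wedge\frac{dt}{t},\qquad \eta_j\in H^0(X,\omega_X(3D)).
\]
Fix $j$ with $\eta_j\neq 0$.
Applying~\eqref{eq:three} to the divisor $t=0$ of $X\times\pp^1$, we get
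\begin{equation}
\label{eq:j}
j>3\ell(a_0).
\end{equation}

\medskip\noindent
{\it Step 2.} We show that $\ell(\nu(\eta_j))\geq j+N$.

\smallskip
Consider the valuation of $F(t)$ given by
\[
\sum_i h_it^i\longmapsto\min_i\bigl(\ell(\nu(h_i))-i\bigr).
\]
It is monomial in the coordinates $z_1,\dots,z_n,t^{-1}$ at the point $(x,\infty)\in X'\times\pp^1$, with non-negative integral weights $\ell(m_1),\dots,\ell(m_n),1$.
Hence it equals $\ord_E$ for a prime divisor $E$ over $X'\times\pp^1$, along which $\dlog z\wedge\frac{dt}{t}$ has a simple pole.
By construction, $\ord_E(y_a)=0$ for all $a$.
So~\eqref{eq:three} says that $\eta$ is regular along $E$, which gives
\[
\ell(\nu(\eta_j))>j.
\]

Now extend $\gamma$ to $F(t)$ by $\gamma(t)=\zeta^{-1}t$.
This automorphism fixes every $y_a$, so it fixes $\eta$.
Thus $\gamma(\eta_j)=\zeta^j\eta_j$.
As $\dlog z$ is invariant, Lemma~\ref{lem:characters} applied to $\eta_j/\dlog z$ shows that
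\[
\ell(\nu(\eta_j))\equiv j\pmod N.
\]
The inequality and the congruence together prove the claim.

\medskip\noindent
{\it Step 3.} We reach a contradiction.

\smallskip
Since $\mu(\Pi)<\frac15$, the body $\frac{14}{5}a_0+\frac15\Pi$ has an interior lattice point $b$.
This body is contained in $3\Pi\subset\Delta_\nu(3D)$.
By Proposition~\ref{prop:interpolation}, there is $\eta'\in H^0(X,\omega_X(3D))$ with $\nu(\eta')=b$, and so
\[
\ell(\nu(\eta'))\leq 3\ell(a_0)+\tfrac15\,w.
\]
Combining this with~\eqref{eq:j}, Step~2 and Lemma~\ref{lem:compare}, we find
\[
N-\tfrac15\,w<\ell(\nu(\eta_j))-\ell(\nu(\eta'))\leq\tfrac{21}{4}\,w.
\]
Hence $N<5.45\,w$, which contradicts~\eqref{eq:thin}.
\end{proof}

\begin{corollary}
\label{cor:split}
Under Assumption~\ref{assumption}, we can write $F=F_0(s)$, where
\begin{enumerate}
\item $F_0$ is a $G$-invariant subfield of transcendence degree $n-1$;
\item $s$ is a $G$-eigenfunction; and,
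\item the image of $G_0$ in $\Aut(F_0)$ is isomorphic to $(\zz/N)^{n-1}$, and it has a fixed point on every projective equivariant model of $F_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:torus}, $\gm$ acts on $F$, commuting with $G$, and $f_a$ has weight $\ell(a)$.
Let $F_0$ be the field of invariants.
It is preserved by $G$.
Any non-zero function $s$ of weight one is transcendental over $F_0$.
The functions $f_as^{-\ell(a)}$ lie in $F_0$, and together with $s$ they generate $F$.
It follows that $F=F_0(s)$ and that these functions generate $F_0$.

Choose a $G$-eigenvector in each weight space of $V$.
Since $\ell$ is primitive and $A-A$ generates $M$, some Laurent monomial of degree zero in these eigenvectors has weight one.
Taking it as $s$ gives (1) and (2).

For (3), take instead $s=f^c$ with $\ell(\bar c)=1$.
Then $F_0$ is generated by $G_0$-eigenfunctions whose values $a-\ell(a)\bar c$ generate $\ker\ell$.
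So the image of $G_0$ in $\Aut(F_0)$ is dual to the image of $\ker\ell$ in $M/NM$, which is $(\zz/N)^{n-1}$.
The restriction of $\nu_0$ to $F_0$ is $G_0$-invariant with residue field $\kk$.
Its center on a projective equivariant model is a fixed closed point.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $m:=\lceil N/2\rceil$, so that $2\leq m\leq n$.
For $d\geq 1$, consider the smooth affine variety
\[
Y_d:=\{y^2=1+x_1^N+\dots+x_d^N\}\subset\mathbb{A}^{d+1}.
\]
It is birational to the double cover of $\pp^d$ branched along the simple normal crossing divisor
\[
x_0^{2m-N}(x_0^N+\dots+x_d^N)=0
\]
of degree $2m$.
This cover has canonical singularities, and its canonical sheaf is the pullback of $\oo(m-d-1)$.
For $d=m$ it is a Fano variety, so $Y_m$ is rationally connected by~\cite{Zha06}.
For $d=m-1$ its canonical sheaf is trivial, so $Y_{m-1}$ is not uniruled.

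Let $G=(\zz/N)^n$ act on $Y_m\times\mathbb{A}^{n-m}$ by multiplying $x_1,\dots,x_m$ and the coordinates of $\mathbb{A}^{n-m}$ by $N$-th roots of unity.
Let $X$ be a smooth projective equivariant compactification.
It is rationally connected, and the point where $y=1$ and all other coordinates vanish is fixed.
Let $H\simeq(\zz/N)^{n-m+1}$ be the subgroup acting trivially on $x_1,\dots,x_{m-1}$.
The fixed locus $X^H$ has a component birational to $Y_{m-1}$.

We claim that having a non-uniruled component of $X^H$ of dimension $m-1$ is an equivariant birational invariant of smooth projective $n$-folds with a faithful $G$-action.
This is a standard type of obstruction, and we include the argument.
The group $H$ acts faithfully on the normal space to a fixed component, so all such components have dimension at most $m-1$.
By equivariant weak factorization~\cite[Theorem 0.3.1]{AKMW02}, it suffices to consider the blow-up $\widetilde X\to X$ of a smooth invariant center $S$.

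The fixed components not contained in $S$ correspond birationally to the fixed components not contained in the exceptional divisor.
The fixed locus in the exceptional divisor is the union of the projectivized eigenbundles of the normal bundle of $S$, over the components $W$ of $S^H$.
If such a projective bundle is non-uniruled of dimension $m-1$, then it is isomorphic to $W$, and $W$ is a component of $X^H$ by the dimension bound.
Conversely, if $W\subset S$ is a component of $X^H$ of dimension $m-1$, then the dimension bound forces each projectivized eigenbundle over $W$ to be a component of $\widetilde X^H$ isomorphic to $W$.
This proves the claim.

For a diagonal action on $\pp^n$, all fixed components are linear subspaces.
As $m-1\geq 1$, the action of $G$ on $X$ is not birationally diagonal.
\end{proof}

\begin{remark}
For $N=2n$ and $n\geq 4$, the variety above is birational to a smooth double cover of $\pp^n$ branched in degree $2n$.
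Such a variety is not rational~\cite{Puk89}.
If $n$ is prime, then $(\zz/n)^n$ acts faithfully on it.
So the rationality statement of Theorem~\ref{thm:main} also fails with any sublinear bound on $p$.
\end{remark}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We argue by induction on $n$.
If $X$ is not uniruled, we take $r=0$ and $Z=X$.
Otherwise, by Corollary~\ref{cor:split}, $X$ is $G$-equivariantly birational to $\pp^1\times X_0$, where $X_0$ is a smooth projective equivariant model of $F_0$ and $G$ acts on $\pp^1$ through a character.
If $n=1$, we are done.
If $n>1$, then $X_0$ and the images of $G$ and $G_0$ in $\Aut(X_0)$ satisfy the assumptions of the theorem, because $\Flt(n-1)\leq\Flt(n)$.
By induction, $F=\kk(Z)(s_1,\dots,s_r)$, where $\kk(Z)$ is $G$-invariant, $Z$ is not uniruled, and the $s_i$ are $G$-eigenfunctions algebraically independent over $\kk(Z)$.
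This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X$ is smooth and projective and that $G$ acts biregularly.
Since $p>n+1$, the subgroup $(\zz/p)^n$ has a fixed point by Theorem~\ref{thm:fixed}.
By Theorem~\ref{thm:flatness}, $p\geq 50\Flt(n)$.
So Theorem~\ref{thm:general} applies.
The variety $Z$ is dominated by $X$, hence it is rationally connected.
As it is not uniruled, it is a point.
Thus $X$ is rational and $G$ is birationally diagonal.
The last assertion holds because $\gm^n$ has only one subgroup isomorphic to $(\zz/p)^n$.
\end{proof}

The same proof gives explicit bounds for composite exponents with no assumption on fixed points.
They are far from linear, because of the index in Theorem~\ref{thm:fixed}.

\begin{corollary}
Let $X$ be a rationally connected variety of dimension $n\geq 1$ and let $G\subset\Bir(X)$ be a finite abelian group containing $(\zz/N)^n$.
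Assume that $N$ is divisible by a power $q$ of a prime $p$ with
\[
q\geq 100n\,p^{\lfloor n/(p-1)\rfloor}.
\]
Then $G$ is birationally diagonal.
In particular, this holds for every $N>(100n\,2^n)!$.
\end{corollary}

\begin{proof}
Pass to a smooth projective equivariant model and put $b:=\lfloor n/(p-1)\rfloor$.
By Theorem~\ref{thm:fixed}, a subgroup of $(\zz/q)^n$ of index dividing $p^b$ has a fixed point.
This subgroup contains $p^b(\zz/q)^n\simeq(\zz/q')^n$, where $q'=q/p^b\geq 100n$.
We conclude as in the proof of Theorem~\ref{thm:main}.
For the last assertion, note that $p^b\leq 2^n$, and that an integer all of whose prime power divisors are at most $k$ divides $k!$.
\end{proof}

\begin{thebibliography}{AKMW02}

\bibitem[AKMW02]{AKMW02}
D.~Abramovich, K.~Karu, K.~Matsuki, and J.~W{\l}odarczyk.
\newblock Torification and factorization of birational maps.
\newblock {\em J. Amer. Math. Soc.}, 15(3):531--572, 2002.

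\bibitem[AI20]{AI20}
F.~Ambro and A.~Ito.
\newblock Successive minima of line bundles.
\newblock {\em Adv. Math.}, 365, 2020.

\bibitem[Bea07]{Bea07}
A.~Beauville.
\newblock $p$-elementary subgroups of the Cremona group.
\newblock {\em J. Algebra}, 314(2):553--564, 2007.

\bibitem[Bir21]{Bir21}
C.~Birkar.
\newblock Singularities of linear systems and boundedness of Fano varieties.
\newblock {\em Ann. of Math. (2)}, 193(2):347--405, 2021.

\bibitem[Bou14]{Bou14}
S.~Boucksom.
\newblock Corps d'Okounkov.
\newblock S\'eminaire Bourbaki, Exp. 1059. {\em Ast\'erisque}, 361, 2014.

\bibitem[Bbk]{Bbk}
N.~Bourbaki.
\newblock {\em Commutative algebra, Chapters 1--7}.
\newblock Springer, 1989.

\bibitem[BMSZ18]{BMSZ18}
M.~V. Brown, J.~McKernan, R.~Svaldi, and H.~R. Zong.
\newblock A geometric characterization of toric varieties.
\newblock {\em Duke Math. J.}, 167(5):923--968, 2018.

\bibitem[EH22]{EH22}
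L.~Escobar and M.~Harada.
\newblock Wall-crossing for Newton--Okounkov bodies and the tropical Grassmannian.
\newblock {\em Int. Math. Res. Not. IMRN}, 2022.

\bibitem[Hau19]{Hau19}
O.~Haution.
\newblock Fixed point theorems involving numerical invariants.
\newblock {\em Compos. Math.}, 155:260--288, 2019.

\bibitem[Ito13]{Ito13}
A.~Ito.
\newblock Okounkov bodies and Seshadri constants.
\newblock {\em Adv. Math.}, 241:246--262, 2013.

\bibitem[KK12]{KK12}
K.~Kaveh and A.~G. Khovanskii.
\newblock Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory.
\newblock {\em Ann. of Math. (2)}, 176(2):925--978, 2012.

\bibitem[KZ24]{KZ24}
J.~Koll\'ar and Z.~Zhuang.
\newblock Essential dimension of isogenies, 2024, arXiv:2402.15362.

\bibitem[KL17]{KL17}
A.~K\"uronya and V.~Lozovanu.
\newblock Infinitesimal Newton--Okounkov bodies and jet separation.
\newblock {\em Duke Math. J.}, 166(7):1349--1376, 2017.

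\bibitem[Laz04]{Laz04}
R.~Lazarsfeld.
\newblock {\em Positivity in algebraic geometry II}.
\newblock Springer, 2004.

\bibitem[LM09]{LM09}
R.~Lazarsfeld and M.~Musta\c{t}\u{a}.
\newblock Convex bodies associated to linear series.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 42(5):783--835, 2009.

\bibitem[Log26]{Log26}
K.~Loginov.
\newblock Finite abelian groups acting on rationally connected threefolds III: Classification, 2026, arXiv:2611.28885.

\bibitem[Mor20]{Mor20}
J.~Moraga.
\newblock Kawamata log terminal singularities of full rank, 2020, arXiv:2007.10322.

\bibitem[Pro11]{Pro11}
Yu.~Prokhorov.
\newblock $p$-elementary subgroups of the Cremona group of rank 3.
\newblock In {\em Classification of algebraic varieties}. Eur. Math. Soc., 2011, arXiv:0909.3302.

\bibitem[PS18]{PS18}
Yu.~Prokhorov and C.~Shramov.
\newblock $p$-subgroups in the space Cremona group.
\newblock {\em Math. Nachr.}, 291, 2018, arXiv:1610.02990.

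\bibitem[Puk89]{Puk89}
A.~V. Pukhlikov.
\newblock Birational automorphisms of a double space and a double quadric.
\newblock {\em Math. USSR-Izv.}, 32(1):233--243, 1989.

\bibitem[RR23]{RR23}
V.~Reis and T.~Rothvoss.
\newblock The subspace flatness conjecture and faster integer programming, 2023, arXiv:2303.14605.

\bibitem[Stacks]{Stacks}
The Stacks project authors.
\newblock {\em The Stacks project}.
\newblock \url{https://stacks.math.columbia.edu}.

\bibitem[TV06]{TV06}
T.~Tao and V.~Vu.
\newblock {\em Additive combinatorics}.
\newblock Cambridge University Press, 2006.

\bibitem[WX26]{WX26}
J.~Wang and F.~Xue.
\newblock The flatness and subspace flatness conjectures, 2026, arXiv:2612.28987.

\bibitem[Xu18]{Xu18}
J.~Xu.
\newblock Finite $p$-groups of birational automorphisms and characterizations of rational varieties, 2018, arXiv:1809.09506.

\bibitem[Xu20]{Xu20}
J.~Xu.
\newblock A remark on the rank of finite $p$-groups of birational automorphisms.
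\newblock {\em C. R. Math. Acad. Sci. Paris}, 358, 2020, arXiv:1912.10865.

\bibitem[ZS60]{ZS60}
O.~Zariski and P.~Samuel.
\newblock {\em Commutative algebra, Vol. II}.
\newblock Van Nostrand, 1960.

\bibitem[Zha06]{Zha06}
Q.~Zhang.
\newblock Rational connectedness of log $\qq$-Fano varieties.
\newblock {\em J. Reine Angew. Math.}, 590:131--142, 2006.

\end{thebibliography}

\end{document}
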